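\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Multiple zeros of linear recurrences]{Multiple zeros of linear recurrences over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the terms of a squarefree linear recurrence over the function field of a complex curve have a bounded number of multiple zeros, and that two coprime recurrences have a bounded number of common zeros at each index. Over the algebraic numbers all these zeros lie in one finite set. The recurrences may have any order, repeated roots and constant roots. Both results come from a bound on unlikely intersections which is uniform in the coefficients of the equations.
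\medskip

Nous montrons que les termes d'une r\'ecurrence lin\'eaire sans facteur carr\'e sur le corps des fonctions d'une courbe complexe ont un nombre born\'e de z\'eros multiples, et que deux r\'ecurrences premi\`eres entre elles ont, \`a chaque indice, un nombre born\'e de z\'eros communs. Sur les nombres alg\'ebriques, tous ces z\'eros appartiennent \`a un m\^eme ensemble fini.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper is about the repeated zeros and the common zeros of linear recurrence sequences whose terms are functions on an algebraic curve. The number of zeros of the $n$-th term usually grows linearly with $n$. To ask that one of them be multiple, or be shared with a second sequence, is to impose two conditions on a single parameter. One expects such an unlikely event to be very rare, unless it is forced by a factorisation of the recurrence itself. We confirm this for recurrences of every order. Throughout, subvarieties are closed and irreducible.

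Let $k$ be an algebraically closed subfield of $\CC$ and let $C$ be a smooth projective curve over $k$. We fix a finitely generated, torsion-free subgroup $\Gamma$ of $k(C)^\times$. Let $C^\circ$ be the set of points at which no element of $\Gamma$ has a zero or a pole. The sequences
\begin{equation}\label{eq:lrs}
u_n=a_1(n)\gamma_1^n+\cdots+a_q(n)\gamma_q^n\qquad(n\ge 0),
\end{equation}
with $a_i\in k(C)[T]$ and $\gamma_i\in\Gamma$, form a ring $R_\Gamma$. It is isomorphic to the group ring $k(C)[T][\Gamma]$, so it has unique factorisation. The words ``squarefree'' and ``coprime'', applied to recurrences, refer to this ring. Every linear recurrence over $k(C)$ takes the shape \eqref{eq:lrs} after we pass to a finite cover of $C$ and split the indices into arithmetic progressions.

\begin{theorem}\label{thm:squarefree}
Let $u\in R_\Gamma$ be non-zero and squarefree.
\begin{enumerate}
\item[(i)] The number of multiple zeros of $u_n$ in $C^\circ$, counted with multiplicity, is bounded as $n$ runs over the indices with $u_n\ne0$.
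\item[(ii)] If $k=\Qbar$, then these multiple zeros lie in a finite set that does not depend on $n$.
\end{enumerate}
\end{theorem}

For instance, only finitely many complex numbers occur as a multiple root of one of the polynomials $1+t^n+(t+1)^n+(t+2)^n$.

Let us recall what was known. Corvaja and Zannier \cite{CZ} showed that a squarefree polynomial in two $S$-units has, outside degenerate cases, a number of multiple zeros which is small compared with the degrees of the units. Guo, Sun and Wang \cite{GSW} extended this to any number of variables, in their work on Pisot's $d$-th root problem. For recurrences these theorems give the bound $o(n)$, and to our knowledge nothing better was available in general. Finiteness was known for equations with two terms: see March\'e and Maurin \cite{MM} on tangencies between a curve and subgroups of a torus. Corvaja, Demeio, Masser and Zannier \cite{CDMZ} treat the analogous question for a section of an elliptic scheme.

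\medskip

The derivatives of the terms of \eqref{eq:lrs} form another recurrence, in which the $a_i$ usually have higher degree. Theorem \ref{thm:squarefree} will therefore follow from a result on common zeros, provided that it allows polynomial coefficients.

\begin{theorem}\label{thm:gcd}
Let $u,v\in R_\Gamma$ be non-zero and coprime.
\begin{enumerate}
\item[(i)] The number of common zeros of $u_n$ and $v_n$ in $C^\circ$, counted with multiplicity, is bounded as $n$ runs over the indices with $u_nv_n\neq0$.
\item[(ii)] If $k=\Qbar$, then these common zeros lie in a finite set that does not depend on $n$.
\end{enumerate}
\end{theorem}

For $f^n-1$ and $g^n-1$ this goes back to Ailon and Rudnick \cite{AR}. Ostafe \cite{Ostafe} treated a polynomial in $f^n$ against a polynomial in $g^n$. Again \cite{CZ,GSW} give $o(n)$ in general. If the $a_i$ do not involve $T$, part (ii) is a problem of Zilber--Pink type in an algebraic torus. When $\Gamma$ has rank at least $3$ the subvariety in question has dimension at least $2$, so Maurin's theorem on curves \cite{Maurin} does not apply. Bays and Habegger \cite{BH} obtained partial results on a special case, that of points on one curve with a power on a second curve. The Zilber--Pink Conjecture for abelian varieties over $\Qbar$ is the subject of the recent preprint \cite{OpenAI}. We do not use that work. We have not compared its method with ours, and the two may overlap.

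\medskip

Behind both theorems is a bound which does not depend on the coefficients. We call functions $f_1,\ldots,f_r$ on $C$ \emph{independent} if $f^\alpha=f_1^{\alpha_1}\cdots f_r^{\alpha_r}$ is non-constant for every non-zero $\alpha\in\ZZ^r$. We write $f^n=(f_1^n,\ldots,f_r^n)$.

\begin{theorem}\label{thm:uniform}
Let $C$ be defined over $\Qbar$, let $f_1,\ldots,f_r\in\Qbar(C)^\times$ be independent, and let $C^\circ$ be the complement of their zeros and poles. For each $D\ge1$ there is a constant $c$ with the following property. Let $n\ge c$, and let $F,G\in\CC(C)[Y_1,\ldots,Y_r]$ be non-zero polynomials of degree at most $D$ whose coefficients are functions of degree at most $D$.
\begin{enumerate}
\item[(i)] If $F$ and $G$ are coprime, then $F(f^n)$ and $G(f^n)$ have at most $c$ common zeros in $C^\circ(\CC)$.
\item[(ii)] If $F$ is squarefree, then $F(f^n)$ has at most $c$ multiple zeros in $C^\circ(\CC)$.
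\end{enumerate}
In both parts the zeros may be counted with multiplicity.
\end{theorem}

This statement is geometric, but our proof is arithmetic. Suppose that many of the points $f(P)^n$ lie on a subvariety $V$ of codimension $2$. The quotients $y/f(t)^n$, with $y\in V$ and $t\in C$, then lie on a hypersurface of degree $O(n)$. The Bogomolov property of curves in $\Gm^2$ forces every equation for these quotients to have height at least of order $n^2$. On the other hand the quotient equals $1$ at each of the pairs $(t,y)=(P,f(P)^n)$. This lets Siegel's Lemma produce a polynomial of much smaller height that vanishes to high order at all of them. A zero estimate shows that this polynomial is an equation after all, which is a contradiction.

The use of two factors with very different weights comes from Vojta's method \cite{Vojta}. Our zero estimate is a form of Faltings's Product Theorem \cite{Faltings} for several points. Amoroso, Masser and Zannier \cite{AMZ} brought auxiliary polynomials to bear on the zeros of power sums, and we rely on their height bound in two places.

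Sections \ref{sec:lrs} to \ref{sec:zero} contain preliminaries. The lower bound for the height of an equation is proved in Section \ref{sec:large} and applied in Section \ref{sec:unlikely}. The three theorems are deduced in Section \ref{sec:proofs}.

\section{Linear recurrences}\label{sec:lrs}

We fix a non-constant function $x\in k(C)$ and put $\partial=d/dx$. Let $\Gamma_0=\Gamma\cap k^\times$. The quotient $\Gamma/\Gamma_0$ embeds in the group of divisors. Hence $\Gamma$ has a basis $\theta_1,\ldots,\theta_l,f_1,\ldots,f_r$, where the $\theta_i$ are a basis of $\Gamma_0$ and the $f_j$ are independent.

As $\Gamma$ is torsion-free, the Skolem--Mahler--Lech Theorem \cite{Lech} takes the following form.

\begin{theorem}\label{thm:sml}
If $u\in R_\Gamma$ is non-zero, then $u_n\ne0$ for all large $n$.
\end{theorem}

Next we bound the order of a single zero, by the usual Wronskian argument.

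\begin{lemma}\label{lem:order}
For each $D$ there is a constant $c$ with the following property. Let $\mathcal A\subseteq\{-D,\ldots,D\}^r$ be non-empty, and for $\alpha\in\mathcal A$ let $b_\alpha\in\CC(C)^\times$ have degree at most $D$. If $n\ge c$, then $g=\sum_{\alpha\in\mathcal A} b_\alpha f^{n\alpha}$ is non-zero, and at every point $P$ of $C$ we have
$$\ord_Pg\le\min_{\alpha\in\mathcal A}\ord_Pf^{n\alpha}+c.$$
\end{lemma}

\begin{proof}
The functions $g_\alpha=b_\alpha f^{n\alpha}$ are units outside a set of bounded cardinality, and the ratio of any two of them has degree at least $n-2D$. Brownawell and Masser \cite{BM} showed that in a vanishing sum of $S$-units without vanishing proper subsum, the ratios of the terms have degree bounded in terms of $\#S$, the genus and the number of terms. So for large $n$ the $g_\alpha$ are linearly independent over $\CC$. In particular $g\ne0$, and the Wronskian $W=\det(\partial^jg_\alpha)$ is non-zero.

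The form $dg_\alpha/g_\alpha$ has boundedly many poles, all simple. Hence the functions $\partial^jg_\alpha/g_\alpha$ with $j<\#\mathcal A$ have bounded degree, and so has $W/\prod g_\alpha$. Therefore $\ord_PW\le\sum_\alpha\ord_Pg_\alpha+O(1)$.

The Wronskian is unchanged if we replace any one function $g_\beta$ by $g$. This gives $\ord_PW\ge\ord_Pg+\sum_{\alpha\ne\beta}\ord_Pg_\alpha-O(1)$. The lemma follows on comparing the two inequalities.
\end{proof}

A non-zero $u\in R_\Gamma$ can be written as $u_n=\sum_{\alpha\in\mathcal A} b_\alpha(n)f^{n\alpha}$ with non-zero $b_\alpha\in R_{\Gamma_0}$. The functions $b_\alpha(n)$ have bounded degree, and by Theorem \ref{thm:sml} they are non-zero for large $n$. So the lemma applies to $u_n$. In particular the zeros of $u_n$ in $C^\circ$ have bounded multiplicity. The same holds for $F(f^n)$ in Theorem \ref{thm:uniform}. \emph{In all three theorems it therefore suffices to count zeros without multiplicity.}

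Differentiation of the terms is a derivation of $R_\Gamma$, which we also denote by $\partial$. In the group ring it is given by $\partial(a\gamma)=(\partial a+Ta\,\partial\gamma/\gamma)\gamma$.

\begin{lemma}\label{lem:reduction}
Each part of Theorem \ref{thm:gcd} implies the same part of Theorem \ref{thm:squarefree}.
\end{lemma}

\begin{proof}
Suppose that $q=\sum a_\gamma\gamma\ne0$ divides $\partial q$, say $\partial q=\lambda q$. The Newton polytope of $\partial q$ in $\Gamma\otimes\RR$ is contained in that of $q$, so $\lambda\in k(C)[T]$. For each $\gamma$ with $a_\gamma\ne0$ we have
$$\partial a_\gamma=(\lambda-T\,\partial\gamma/\gamma)\,a_\gamma .$$
Comparing degrees in $T$, we see that the bracket lies in $k(C)$. Thus $\partial\gamma/\gamma$ is the coefficient of $T$ in $\lambda$, and every non-zero coefficient of $a_\gamma$ has logarithmic derivative $\lambda(0)$. It follows that $q$ is a unit times an element of $k[T][\Gamma_0]$.

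The $n$-th term of a non-zero element of $k[T][\Gamma_0]$ is a non-zero constant for large $n$. So we may remove the irreducible factors of this kind from $u$. If a unit remains, there is nothing to prove. Otherwise no irreducible factor $q$ of $u$ divides $\partial q$. As $u$ is squarefree, $\partial u$ is then non-zero and coprime to $u$. Away from the poles and ramification points of $x$, a multiple zero of $u_n$ is a common zero of $u_n$ and $\partial u_n$.
\end{proof}

\section{Heights}\label{sec:heights}

From here to the end of Section \ref{sec:unlikely}, the curve $C$, the non-constant function $x$ and the independent functions $f_1,\ldots,f_r$ are defined over $\Qbar$. All constants may depend on them. We write $C^*$ for the complement of the poles of $x$ and of the zeros and poles of the $f_j$.

We use the absolute logarithmic Weil height $h$. The height of a non-zero vector, linear form or polynomial is the projective height of its coefficients. The symbol $\sum_v$ denotes a sum over the places of a sufficiently large number field $K$, with the weights $[K_v:\QQ_v]/[K:\QQ]$. For $P\in C^*(\Qbar)$ we set $h(P)=h(x(P))$. Then $h(f_j(P))\le c(1+h(P))$ for some constant $c$.

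\subsection{Known results}

We need Siegel's Lemma in a form that does not involve a discriminant.

\begin{lemma}\label{lem:siegel}
Let $E\subseteq\Qbar^N$ be a subspace of codimension $\rho<N$ which is cut out by linear forms of height at most $B$. Then $E$ contains a non-zero vector of height at most
$$\frac{\rho}{N-\rho}(B+\log N)+\log N+1.$$
\end{lemma}

\begin{proof}
Some $\rho$ of the forms already cut out $E$. So the height $h(E)$ of the subspace, taken with Euclidean norms at the infinite places, is at most $\rho(B+\log N)$. By \cite[Lemme 4.7]{DP}, which rests on Zhang's inequalities \cite{Zhang}, there is a non-zero vector in $E$ of height at most $h(E)/\dim E+\log\dim E+1$.
\end{proof}

Gelfond's inequality \cite[Theorem 1.6.13]{BG} states that non-zero polynomials $Q_1,\ldots,Q_m$ in $r+1$ variables with product $Q$ satisfy
\begin{equation}\label{eq:gelfond}
h(Q_1)+\cdots+h(Q_m)\le h(Q)+(r+1)\deg Q.
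\end{equation}

For a non-zero Laurent polynomial $q$ over $\Qbar$ put $\hat h(q)=\sum_v\log M_v(q)$. Here $M_v$ is the Mahler measure if $v$ is infinite and the largest absolute value of a coefficient if $v$ is finite. The function $\hat h$ is non-negative and additive on products. It is unchanged when all variables are raised to the $n$-th power. If $q$ has $N$ terms, then $\hat h(q)\le h(q)+\log N$.

The number $\hat h(q)$ is the normalised height of the hypersurface $q=0$. The next result is the uniform Bogomolov property for curves, due to Bombieri and Zannier \cite{BZ}. In terms of the normalised height it can be found in David and Philippon \cite{DP}.

\begin{theorem}\label{thm:bogomolov}
For each $d$ there is $\kappa(d)>0$ with the following property. If $q\in\Qbar[U_1,U_2]$ is irreducible of degree at most $d$ and defines a curve in $\Gm^2$ which is not a translate of a subtorus, then $\hat h(q)\ge\kappa(d)$.
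\end{theorem}

Amoroso, Masser and Zannier \cite[Theorem 1.5]{AMZ} proved the following. Let $g_1,\ldots,g_m\in\Qbar(C)^\times$ be such that some ratio $g_i/g_j$ is non-constant. Then there is $c$ such that, if $n\ge c$ and $\sum a_ig_i(P)^n=0$ with algebraic $a_i$ and no vanishing proper subsum, then $h(P)\le c(1+h(a_1:\cdots:a_m)/n)$. On passing to a minimal vanishing subsum we obtain the version that we shall use.

\begin{theorem}[Amoroso--Masser--Zannier]\label{thm:amz}
For each $D$ there is a constant $c$ with the following property. If $n\ge c$, if $G\in\Qbar[Y_1,\ldots,Y_r]$ is non-zero of degree at most $D$, and if $P\in C^*(\Qbar)$ satisfies $G(f(P)^n)=0$, then $h(P)\le c(1+h(G)/n)$.
\end{theorem}

\subsection{Taylor coefficients}

The following form of Eisenstein's Theorem is standard.

\begin{lemma}\label{lem:eisenstein}
Let $A\in\Qbar[w_1,\ldots,w_e,T]$ have degree at most $D$. Suppose that $A$ vanishes at the origin and that $\partial A/\partial T$ does not. Let $g=\sum_{\beta\ne0}g_\beta w^\beta$ be the power series with $A(w,g)=0$. There are real numbers $R_v\ge1$ such that
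$$|g_\beta|_v\le R_v^{|\beta|}\quad\text{for all }\beta,v,\qquad\text{and}\qquad\sum_v\log R_v\le 2h(A)+c(e,D).$$
\end{lemma}

\begin{proof}
After scaling, $A=T-\sum a_{\beta j}w^\beta T^j$, where the sum is over pairs with $2|\beta|+j\ge2$ and $|\beta|+j\le D$. Let $\mu$ be a coefficient of $A$ with $|\mu|_v$ maximal, so that $|\mu|_v\ge1$. The series $\tilde g(w)=\mu g(w/\mu^2)$ satisfies
$$\tilde g=\sum a_{\beta j}\mu^{1-2|\beta|-j}\,w^\beta\tilde g^{\,j},$$
and all coefficients in this equation have absolute value at most $1$. We solve it recursively. If $v$ is finite, the coefficients of $\tilde g$ have absolute value at most $1$. If $v$ is infinite, $\tilde g$ is majorised by the solution of the equation in which every coefficient is replaced by $1$. That solution depends only on $e$ and $D$, and it converges by the Implicit Function Theorem. So we may take $R_v=|\mu|_v^2$ at the finite places and a constant multiple of this at the infinite places.
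\end{proof}

\section{A zero estimate}\label{sec:zero}

The proof in this section is that of the Product Theorem \cite{Faltings}; see also \cite{Evertse}. We give it in full because we need one exceptional set that serves for all points at once.

\begin{proposition}\label{prop:zero}
For each $M\ge2$ and $0<\epsilon<1$ there is a constant $c$ with the following property. Let $d_2=\cdots=d_M=d\ge1$ and $d_1\ge cd$ be integers. Let $\Psi\in\Qbar[X_1,\ldots,X_M]$ be non-zero, of degree at most $d_i$ in $X_i$. Then there are non-zero polynomials $p(X_1)$ and $q(X_2,\ldots,X_M)$ of degree at most $c$ such that $pq$ vanishes at every point where
$$\partial^\beta\Psi=0\quad\text{for all }\beta\text{ with }\ \frac{\beta_1}{d_1}+\cdots+\frac{\beta_M}{d_M}\le\epsilon.$$
\end{proposition}

\begin{proof}
We call $\sum\beta_i/d_i$ the weight of $\beta$ and put $\eta=\epsilon/M$. For $0\le l\le M$ let $I_l$ be the ideal generated by the derivatives of $\Psi$ of weight at most $l\eta$, and let $W_l$ be its zero set. Thus $\Aff^M\ne W_0\supseteq\cdots\supseteq W_M$, and we must find $pq$ vanishing on $W_M$.

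A point of $W_M$ lies in a chain $Z_M\subseteq\cdots\subseteq Z_0$, where $Z_l$ is a component of $W_l$. These $M+1$ varieties have dimension less than $M$, so two consecutive ones coincide. We call $Z$ \emph{stable of level $l$} if it is a component of both $W_l$ and $W_{l+1}$. The stable varieties cover $W_M$.

Let $Z$ be stable of level $l$, and let $\lambda(Z)$ be the length of the local ring of $\Aff^M$ along $Z$ modulo $I_l$. Let $J$ be a set of indices such that the $X_j$ with $j\in J$ form a transcendence basis of $\Qbar(Z)$. Put $e_J(Z)=[\Qbar(Z):\Qbar(X_J)]$. We regard $I_l$ as an ideal in the remaining variables over an algebraic closure of $\Qbar(X_J)$. Then $Z$ gives $e_J(Z)$ isolated zeros of $I_l$, each of length $\lambda(Z)$. The multihomogeneous B\'ezout inequality, applied to $M-\#J$ generic linear combinations of the generators of $I_l$, yields
\begin{equation}\label{eq:bezout}
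\sum_Z e_J(Z)\lambda(Z)\le M!\prod_{i\notin J}d_i .
\end{equation}
The sum is over the stable varieties of level $l$ for which $J$ gives a transcendence basis.

Now let $\beta$ be supported outside $J$, with $\beta_i\le\eta d_i/M$ for all $i$. By the Leibniz rule $\partial^\beta$ maps $I_l$ into $I_{l+1}$. So evaluation of $\partial^\beta$ at one of the isolated zeros above is a linear form that kills $I_l$. These forms are linearly independent, whence
\begin{equation}\label{eq:length}
\lambda(Z)\ge(\eta/M)^M\prod_{i\notin J}d_i .
\end{equation}
Therefore $\sum_Ze_J(Z)\le c_0=M!(M/\eta)^M$. In particular there are at most $M2^Mc_0$ stable varieties.

Suppose that $X_1$ is non-constant on $Z$ but algebraic over the other coordinates. Then we may use \eqref{eq:bezout} with a set $J$ containing $1$, and \eqref{eq:length} with a set $J$ not containing $1$. This gives $d_1\le c_0d$, which we exclude by taking $c>c_0$.

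So on each stable $Z$ either $X_1$ is constant or $X_2,\ldots,X_M$ are algebraically dependent. In the first case $Z$ contributes a linear factor to $p$. In the second case we take a minimal dependent subset of $X_2,\ldots,X_M$ and the irreducible relation among its members. The degree of this relation in any one variable is at most $e_J(Z)\le c_0$, where $J$ extends the other members to a transcendence basis. We let $q$ be the product of these relations.
\end{proof}

\section{Equations of large height}\label{sec:large}

We use coordinates $Z_0,\ldots,Z_r$ on $\Aff^{r+1}$. For $P\in C^*$ we put
$$z_n(P)=(x(P),f_1(P)^n,\ldots,f_r(P)^n).$$
To a polynomial $Q\in\Qbar[Z_0,\ldots,Z_r]$ we attach the function
$$Q^{[n]}(t,z)=Q\bigl(z_0,\,z_1f_1(t)^{-n},\ldots,z_rf_r(t)^{-n}\bigr)$$
on $C^*\times\Aff^{r+1}$. In this section $r\ge2$.

\begin{definition}
A subvariety $V\subseteq\Aff^{r+1}$ over $\Qbar$ is called $D$-admissible if it has dimension $r-1$ and degree at most $D$, if $Z_0,\ldots,Z_{r-2}$ are algebraically independent on $V$, and if no coordinate vanishes identically on $V$.
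\end{definition}

For such a $V$ and $j\in\{r-1,r\}$, we let $A_j\in\Qbar[Z_0,\ldots,Z_{r-2},Z_j]$ be the irreducible polynomial that vanishes on $V$. It is unique up to a scalar and has degree at most $D$.

\begin{proposition}\label{prop:large}
For all $D,L\ge1$ there is a constant $c$ with the following property. Let $n\ge c$ and let $V$ be $D$-admissible. Let $Q$ be a non-zero polynomial of degree at most $Ln$ such that $Q^{[n]}$ vanishes on $C^*\times V$. Then
$$n^2(1+h(P))\le c\,h(Q)$$
for every $P\in C^*(\Qbar)$ with $z_n(P)\in V$.
\end{proposition}

We keep these hypotheses for the rest of the section. Implied constants depend on $D$ and $L$, and $n$ is large in terms of them. The proof consists of two degenerations, the first on $V$ and the second on $C$.

\begin{lemma}\label{lem:first}
We have $h(Q)\gg n^2$.
\end{lemma}

\begin{proof}
Choose a real valuation $\omega$ of $\Qbar(V)$, trivial on $\Qbar$, such that $\omega(Z_0),\ldots,\omega(Z_{r-2})$ are linearly independent over $\QQ$. Its residue field is $\Qbar$. The lattice
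$$\Lambda=\{\alpha\in\ZZ^{r+1};\ \omega(Z^\alpha)=0\}$$
is saturated and has rank $2$. Two monomials of $A_j$ must have the same valuation, and their exponents of $Z_j$ must differ. Hence $\Lambda$ contains two independent vectors with entries at most $D$ in absolute value. So $\Lambda$ belongs to a finite set, and we fix a basis $\lambda_1,\lambda_2$ for each member of this set.

For $\alpha\in\ZZ^{r+1}$ let $\alpha'\in\ZZ^r$ be obtained by dropping $\alpha_0$. As $\omega(Z_0)\ne0$, the vectors $\lambda_1',\lambda_2'$ are linearly independent. So the functions $g_i=f^{-\lambda_i'}$ are independent. The closure $C'$ of the image of $(g_1,g_2)$ in $\Gm^2$ is therefore a curve which is not a translate of a subtorus. Its stabiliser is finite, and $C'$ too belongs to a finite set.

Write $Q=\sum q_\alpha Z^\alpha$. For every $t\in C^*(\Qbar)$ we have $\sum q_\alpha f(t)^{-n\alpha'}Z^\alpha=0$ in $\Qbar(V)$. The exponents of the terms of least valuation lie in one coset of $\Lambda$. We divide by the factor $f(t)^{-n\alpha'}Z^\alpha$ of one such term and pass to the residue field. The result is
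$$q\bigl(b_1g_1(t)^n,\,b_2g_2(t)^n\bigr)=0 .$$
Here $b_i\in\Qbar^\times$ is the residue of $Z^{\lambda_i}$, and $q$ is a non-zero Laurent polynomial, independent of $t$, whose coefficients are among those of $Q$.

It follows that $q(U_1^n,U_2^n)$ vanishes on the translate $(\xi_1,\xi_2)C'$ whenever $\xi_1^n=b_1$ and $\xi_2^n=b_2$. There are $\gg n^2$ distinct curves among these translates, and they all have the degree of $C'$. By Theorem \ref{thm:bogomolov} and the additivity of $\hat h$ we find $\hat h(q)\gg n^2$. Finally $\hat h(q)\le h(Q)+O(\log n)$.
\end{proof}

\begin{lemma}\label{lem:second}
There is an irreducible polynomial $A$ that vanishes on $V$, with $\deg A\ll1$ and $h(A)\ll n+h(Q)/n$.
\end{lemma}

\begin{proof}
We let $\Gm^r$ act on the last $r$ coordinates, and denote the action by a dot. For $P\in C$ put $\rho(P)=-(\ord_Pf_1,\ldots,\ord_Pf_r)$. These finitely many vectors span $\QQ^r$, because the $f_j$ are independent. The variety $V$ has dimension $r-1$ and lies in no coordinate hyperplane, so it is not stable under $\Gm^r$. Hence there is $P_0\in C$ such that $V$ is not stable under the one-parameter subgroup given by $\rho=\rho(P_0)$.

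The closure of the orbit of $V$ under this subgroup is an irreducible hypersurface of bounded degree. Let $A$ be its equation. We give $Z_0$ the weight $0$ and $Z_j$ the weight $\rho_j$. Then $A$ is homogeneous, say of weight $\ell$, and it divides every homogeneous polynomial that vanishes on $V$. Since $A$ is irreducible and $Z_0$ is not constant on $V$, we have
\begin{equation}\label{eq:nonzero}
A(z_0,Z_1,\ldots,Z_r)\ne0\qquad\text{for every }z_0\in\Qbar .
\end{equation}

Let $s$ be a local parameter at $P_0$. Write $f_j^{-1}=b_js^{\rho_j}\phi_j$ with $b_j\in\Qbar^\times$ and $\phi_j\in1+s\Qbar[[s]]$. Let $Q_0$ be the part of least weight of $Q(b^n\cdot Z)$. Then $h(Q_0)\le h(Q)+O(n^2)$.

For $z\in V$ we expand the identity $Q^{[n]}(t,z)=0$ in powers of $s$. The part of weight $i$ comes with the factor $s^{ni}$. Therefore
\begin{equation}\label{eq:congruence}
Q_0(\phi^n\cdot z)\equiv0\pmod{s^n}.
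\end{equation}
Write $Q_0=A^mB$, where $A$ does not divide $B$. As $B$ is homogeneous, it does not vanish on $V$. We fix $z\in V(\Qbar)$ with $B(z)\ne0$ and with no coordinate equal to zero. Then $B(\phi^n\cdot z)$ is a unit in $\Qbar[[s]]$.

By homogeneity,
$$s^{n\ell}A(\phi^n\cdot z)=A(b^{-n}f^{-n}\cdot z).$$
By \eqref{eq:nonzero} the right side is a non-trivial linear combination of functions $f^{-n\alpha}$ with $\alpha$ bounded, each of order $n\ell$ at $P_0$. Lemma \ref{lem:order} shows that $A(\phi^n\cdot z)$ has bounded order in $s$. So \eqref{eq:congruence} forces $m\gg n$. Now \eqref{eq:gelfond} gives $m\,h(A)\le h(Q_0)+O(n)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Let $A$ be as in Lemma \ref{lem:second}. The polynomial $G=A(x(P),Y_1,\ldots,Y_r)$ is non-zero by \eqref{eq:nonzero}. It vanishes at $f(P)^n$, and $h(G)\le h(A)+O(1+h(P))$. Theorem \ref{thm:amz} gives
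$$h(P)\ll 1+\frac{h(Q)}{n^2}+\frac{h(P)}{n}.$$
For large $n$ the last term can be absorbed on the left. We conclude with Lemma \ref{lem:first}.
\end{proof}

\section{Unlikely intersections with a varying subvariety}\label{sec:unlikely}

We can now prove the central result. It involves no hypothesis on the height or on the field of definition of $V$.

\begin{theorem}\label{thm:main}
For each $D$ there is a constant $c$ with the following property. If $n\ge c$ and $V\subseteq\Aff^{r+1}$ is a complex subvariety of dimension at most $r-1$ and degree at most $D$, then there are at most $c$ points $P\in C^*(\CC)$ with $z_n(P)\in V$.
\end{theorem}

The proof is by contradiction and occupies the rest of this section.

\subsection{A minimal counterexample}

A subvariety $V$ as in the theorem lies in the zero set of two coprime polynomials of degree at most $D$. For given $n$ and $\nu$, consider the condition that two such polynomials are coprime and vanish at the images of $\nu$ distinct points of $C^*$. It is constructible over $\Qbar$. If it can be met over $\CC$, then it can be met over $\Qbar$.

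So if the theorem fails, B\'ezout's inequality provides a sequence of triples $(n,V,\Sigma)$ as follows. The subvarieties $V$ are defined over $\Qbar$, have bounded degree and have the same dimension $e\le r-1$. The sets $\Sigma\subseteq C^*(\Qbar)$ are finite and $z_n(\Sigma)\subseteq V$. Both $n$ and $\#\Sigma$ tend to infinity. We choose such a sequence with $e$ minimal, and from now on $D$ denotes a bound for its degrees. Minimality and B\'ezout's inequality give the following.
\begin{enumerate}
\item[(G)] For each $d$ there is $\mu(d)$ such that, for every triple in the sequence, a polynomial of degree at most $d$ that does not vanish on $V$ vanishes at $z_n(P)$ for at most $\mu(d)$ points $P\in\Sigma$.
\end{enumerate}

The function $x$ takes each value boundedly often. So $Z_0$ is non-constant on $V$ for all but finitely many triples, and $e\ge1$. After passing to a subsequence and renumbering the $f_j$, we may suppose that $Z_0,\ldots,Z_{e-1}$ are algebraically independent on $V$. We forget $f_{e+2},\ldots,f_r$ and replace $V$ by the closure of its projection. This preserves (G). Now $r=e+1\ge2$ and $V$ is $D$-admissible.

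Let $B_j(X,T)$ be the irreducible polynomial with $B_j(x,1/f_j)=0$. We remove from $\Sigma$ the ramification points of $x$ and the points where some $(\partial B_j/\partial T)(x,1/f_j)$ vanishes. We also remove the points $P$ for which $\partial A_j/\partial Z_j$ vanishes at $z_n(P)$ for $j=r-1$ or $j=r$. By (G) only boundedly many points are lost.

Let $0<\epsilon<1$ and an integer $m>\mu(D)$ be given; they will be chosen at the end. The constants $c_1,c_2,\ldots$ below do not depend on $\epsilon$, on $m$ or on the triple. We take a triple far out in the sequence, choose distinct points $P_1,\ldots,P_m\in\Sigma$, and put
$$H=1+\max_i h(P_i).$$
The coordinates of the $z_n(P_i)$ have height $O(nH)$. By (G), the scalar multiples of $A_j$ are the only polynomials in $Z_0,\ldots,Z_{r-2},Z_j$ of degree at most $\deg A_j$ that vanish at all these points. So Lemma \ref{lem:siegel} gives
\begin{equation}\label{eq:heightA}
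h(A_j)\le c_1nH\qquad(j=r-1,r).
\end{equation}

\subsection{The auxiliary polynomial}

Let $\delta\ge1$ be an integer. The polynomials $Q\in\Qbar[Z_0,\ldots,Z_r]$ of degree at most $\delta$ form a space of dimension $N\ge\delta^{r+1}/(r+1)!$. Their restrictions to $V$ span a space of dimension $O(\delta^{r-1})$. The functions $f^{-n\alpha}$ with $\alpha\ge0$ and $|\alpha|\le\delta$ span a space of dimension $O(n\delta)$, since their poles are bounded by a single divisor of degree $O(n\delta)$. So the restrictions of the $Q^{[n]}$ to $C^*\times V$ span a space of dimension at most $c_2n\delta^r$.

We fix an integer $L\ge2c_2(r+1)!$ and put $\delta=Ln$. Then the $Q$ for which $Q^{[n]}$ vanishes on $C^*\times V$ form a subspace of codimension at most $N/2$.

Let $P$ be one of the $P_i$ and put $z=z_n(P)$. The variety $C^*\times V$ is smooth at $(P,z)$. It has the local coordinates
$$s=x(t)-x(P),\qquad w_0=Z_0-z_0,\qquad w_j=Z_j/z_j-1\quad(1\le j\le r-2).$$

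\begin{lemma}\label{lem:aux}
There is a non-zero $Q$ of degree at most $\delta$ with
$$h(Q)\le c_3\bigl(\epsilon\log(2/\epsilon)+1/n\bigr)n^2H$$
and with the following property. At each of the $m$ points $(P_i,z_n(P_i))$ of $C^*\times V$, the coefficient of $s^aw^\beta$ in $Q^{[n]}$ vanishes whenever $a\le\epsilon n\delta$ and $|\beta|\le\epsilon\delta$.
\end{lemma}

\begin{proof}
The conditions are linear in $Q$, and they hold when $Q^{[n]}$ vanishes on $C^*\times V$. So they define a subspace of codimension at most $N/2$, however large $m$ may be. By Lemma \ref{lem:siegel}, and since $\log N=O(\log n)$, it suffices to prove a bound of the stated shape for the height of each condition.

We work at $(P,z)$. Since $z_j=f_j(P)^n$ for $j\ge1$, the monomial $Z^\alpha$ gives
\begin{equation}\label{eq:monomial}
(Z^\alpha)^{[n]}=(z_0+w_0)^{\alpha_0}\prod_{j=1}^r\Bigl(\frac{Z_j}{z_j}\Bigr)^{\alpha_j}\prod_{j=1}^r\Bigl(\frac{f_j(P)}{f_j(t)}\Bigr)^{n\alpha_j}.
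\end{equation}
For $j=r-1,r$ we apply Lemma \ref{lem:eisenstein} to $Z_j/z_j-1$. This series in $w$ satisfies the equation obtained from $A_j$ by the change of coordinates, which has height $O(nH)$ by \eqref{eq:heightA}. For all $j$ we also apply it to $f_j(P)/f_j(t)-1$. This series in $s$ satisfies an equation of height $O(H)$ obtained from $B_j$. We get $R_v,R_v'\ge1$ with
$$\sum_v\log R_v\le c_4nH,\qquad\sum_v\log R_v'\le c_4H.$$
The coefficient of $w^\beta$ in any $Z_j/z_j$ has $v$-adic absolute value at most $R_v^{|\beta|}$. The coefficient of $s^a$ in any $f_j(P)/f_j(t)$ has $v$-adic absolute value at most $(R_v')^a$.

Let $|\alpha|\le\delta$. If $v$ is finite, the coefficient of $s^aw^\beta$ in \eqref{eq:monomial} has absolute value at most
$$\max\{1,|z_0|_v\}^\delta\,(R_v')^aR_v^{|\beta|}.$$
If $v$ is infinite, we use the polydisc $|s|\le\epsilon/(2R_v')$, $|w_j|\le1/(4rR_v)$. On it $|Z_j/z_j|\le2$ and $|f_j(P)/f_j(t)|\le1+\epsilon$. By Cauchy's inequality the coefficient has absolute value at most
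$$(2\max\{1,|z_0|_v\})^\delta\,(1+\epsilon)^{n\delta}\,(2R_v'/\epsilon)^a\,(4rR_v)^{|\beta|}.$$
These bounds do not depend on $\alpha$. We take logarithms and sum over $v$. Unless it is zero, the linear form attached to $(P,a,\beta)$ has height at most
$$\delta H+\epsilon n\delta+a\bigl(c_4H+\log(2/\epsilon)\bigr)+|\beta|\bigl(c_4nH+\log4r\bigr).$$
As $a\le\epsilon n\delta$, $|\beta|\le\epsilon\delta$ and $\delta=Ln$, this is of the required shape.
\end{proof}

\subsection{Conclusion of the proof}

\begin{lemma}\label{lem:vanish}
If $m$ and $n$ are large in terms of $\epsilon$ and the function $\mu$, then the polynomial $Q$ of Lemma \ref{lem:aux} satisfies $Q^{[n]}=0$ on $C^*\times V$.
\end{lemma}

\begin{proof}
Suppose that the restriction $\Phi$ of $Q^{[n]}$ to $C^*\times V$ is non-zero. We write $X$ for the function $x(t)$. The function field of $C^*\times V$ has bounded degree over the fraction field of the polynomial ring
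$$\mathcal O=\Qbar[X,Z_0,\ldots,Z_{r-2}].$$
Let $a_j$ be the leading coefficient of $A_j$ as a polynomial in $Z_j$. Fix a non-zero $b\in\Qbar[X]$ such that all the $b/f_j$ are integral over $\Qbar[X]$. Then
$$\Phi'=(a_{r-1}a_r)^\delta\, b^{n\delta}\,\Phi$$
is non-zero and integral over $\mathcal O$. Let $\Psi\in\mathcal O$ be the constant term of its minimal polynomial. It is non-zero and lies in $\Phi'\mathcal O[\Phi']$. So $\Psi$ is a multiple of $\Phi$ in the local ring at each point $(P_i,z_n(P_i))$. Therefore $\Psi$ also has the vanishing property of Lemma \ref{lem:aux}.

To bound the degrees of $\Psi$, we extend the valuations $-\deg_X$ and $-\deg_{Z_i}$ to an algebraic closure. Every conjugate of $Z_{r-1}$ or $Z_r$ has degree $0$ in $X$ and bounded degree in each $Z_i$. Every conjugate of $1/f_j$ has bounded degree in $X$ and degree $0$ in each $Z_i$. Up to sign, $\Psi$ is the product of the conjugates of $\Phi'$. Hence, for some integer $c_5\ge1$,
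$$\deg_X\Psi\le c_5n\delta,\qquad\deg_{Z_i}\Psi\le c_5\delta.$$

We apply Proposition \ref{prop:zero} with $M=r$, $d=c_5\delta$, $d_1=nd$, and with $\epsilon/c_5$ in place of $\epsilon$. For $n$ large in terms of $\epsilon$, it gives non-zero polynomials $p(X)$ and $q(Z_0,\ldots,Z_{r-2})$ of degree at most some $c(\epsilon)$ whose product vanishes at all our $m$ points. At these points $X=Z_0$. So $p(Z_0)\,q(Z_0,\ldots,Z_{r-2})$ vanishes at every $z_n(P_i)$. It does not vanish on $V$, and so (G) gives $m\le\mu(2c(\epsilon))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c_6$ be the constant of Proposition \ref{prop:large} for our $D$ and $L$. We first fix $\epsilon$ with $c_3c_6\,\epsilon\log(2/\epsilon)<1/2$. Then we fix $m$ as required by Lemma \ref{lem:vanish}. Finally we take a triple with $\#\Sigma\ge m$ and with $n$ large. Proposition \ref{prop:large} applies to $Q$ and to a point $P_i$ of greatest height. With Lemma \ref{lem:aux} it gives
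$$n^2H\le c_6h(Q)\le\Bigl(\frac12+\frac{c_3c_6}{n}\Bigr)n^2H.$$
This is false for large $n$.
\end{proof}

\section{Common zeros and multiple zeros}\label{sec:proofs}

Recall from Section \ref{sec:lrs} that we need not keep track of multiplicities.

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
We may assume $r\ge1$. For (i) we discard the boundedly many points of $C$ at which $x$ or a coefficient of $F$ or $G$ has a pole. Over the remaining open set we consider the locus $F=G=0$ in $C\times\Aff^r$. The functions of degree at most $D$ on $C$ form a bounded family. So this locus has boundedly many components, each of bounded degree.

A component that lies over a single point of $C$ accounts for at most one common zero. Any other component has dimension at most $r-1$, because $F$ and $G$ are coprime. We apply Theorem \ref{thm:main} to the closure of its image under $(P,y)\mapsto(x(P),y)$. This proves (i).

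For (ii) we may assume that $F$ is not divisible by any $Y_j$ and does not lie in $\CC(C)$. Consider the derivation
$$\nabla=\partial+n\sum_{j=1}^r\frac{\partial f_j}{f_j}\,Y_j\frac{\partial}{\partial Y_j}$$
of $\CC(C)[Y_1,\ldots,Y_r]$. We have $\partial(F(f^n))=(\nabla F)(f^n)$, and the coefficients of $\nabla F$ have degree bounded independently of $n$. By (i) it suffices to show that $F$ and $\nabla F$ are coprime for large $n$.

As $F$ is squarefree, a common irreducible factor $q$ divides $\nabla q$. So $\nabla q=\lambda q$ with $\lambda\in\CC(C)$. The polynomial $q$ has at least two terms, say $aY^\alpha$ and $bY^\beta$. Both $af^{n\alpha}$ and $bf^{n\beta}$ have logarithmic derivative $\lambda$, so their ratio is constant. Hence $a/b$ has degree at least $n$. But by Gauss's Lemma the degree of $a/b$ is at most the function field height of the coefficient vector of $F$, which is bounded in terms of $D$ and $r$.
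\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gcd}(ii)]
We use the basis of $\Gamma$ from Section \ref{sec:lrs}. After multiplying by units we have
$$u_n=F(n,\theta^n,f^n),\qquad v_n=G(n,\theta^n,f^n)$$
with coprime $F,G\in\Qbar(C)[T,\Theta_1,\ldots,\Theta_l,Y_1,\ldots,Y_r]$. Put $F_n=F(n,\theta^n,Y)$ and $G_n=G(n,\theta^n,Y)$. We may ignore finitely many indices and finitely many points of $C$.

By Theorem \ref{thm:sml}, $F_n$ and $G_n$ are non-zero for large $n$. For each $j$ the ideal $(F,G)$ contains a non-zero polynomial that does not involve $Y_j$. For large $n$ it remains non-zero when we put $(T,\Theta)=(n,\theta^n)$. Hence $F_n$ and $G_n$ are coprime for large $n$.

Theorem \ref{thm:uniform}(i) now bounds the number of common zeros of $u_n$ and $v_n$. The set of these zeros is stable under the Galois group of a number field over which all the data are defined. So the common zeros have bounded degree over $\QQ$.

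It remains to bound their height. Regard $F$ and $G$ as polynomials in $Y$. Their coefficients, taken together, have no common factor in $\Qbar(C)[T,\Theta]$. Outside finitely many fibres over $C$, the common zero set of these coefficients in $C\times\Aff^{l+1}$ therefore has dimension at most $l$. Its projection to $\Aff^{l+1}$ lies in a hypersurface. By Theorem \ref{thm:sml}, the point $(n,\theta^n)$ avoids this hypersurface for large $n$.

So if $n$ is large and $P$ is a common zero outside a fixed finite set, then one of $F_n$ and $G_n$ specialises at $P$ to a non-zero polynomial over $\Qbar$. This polynomial has height $O(n+h(P))$ and vanishes at $f(P)^n$. Theorem \ref{thm:amz} gives $h(P)\ll1+h(P)/n$, so $h(P)$ is bounded. Northcott's Theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gcd}(i)]
We specialise to $\Qbar$. Let $F$ and $G$ be as in the last proof, now over $k(C)$. Choose a finitely generated subring $\mathcal B\subseteq k$ with $\Gamma_0\subseteq\mathcal B^\times$, over which $C$ has a smooth projective model with geometrically irreducible fibres. We may suppose that the $f_j$ and the non-zero coefficients of $F$ and $G$ are units outside a finite set $S$ of pairwise disjoint sections. The dimension of fibres is constructible. So after inverting an element of $\mathcal B$, we may also suppose that $F$ and $G$ remain coprime on every fibre.

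There is a ring homomorphism $\mathcal B\to\Qbar$ that is injective on the finitely generated, torsion-free group $\Gamma_0$; see \cite{Rumely}. It preserves the divisors of the $f_j$, so $\Gamma$ specialises injectively. The specialised recurrences $\bar u$ and $\bar v$ are non-zero and coprime, and part (ii) applies to them.

For a sufficiently large constant $\kappa$, we may view $u_n$ as a section of the line bundle attached to
$$E_n=\sum_{P\in S}\bigl(\kappa-n\min_\gamma\ord_P\gamma\bigr)P,$$
where $\gamma$ runs over the elements of $\Gamma$ that occur in $u$. Let $\mathfrak z(u_n)$ be the zero divisor of this section. We define $\mathfrak z(v_n)$, $\mathfrak z(\bar u_n)$ and $\mathfrak z(\bar v_n)$ in the same way.

Extend the homomorphism to a place of $k$ with values in $\Qbar$. For large $n$ we have $\bar u_n\bar v_n\ne0$. Reduction of points then carries $\mathfrak z(u_n)$ to $\mathfrak z(\bar u_n)$ and $\mathfrak z(v_n)$ to $\mathfrak z(\bar v_n)$. Therefore
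$$\deg\min\{\mathfrak z(u_n),\mathfrak z(v_n)\}\le\deg\min\{\mathfrak z(\bar u_n),\mathfrak z(\bar v_n)\}.$$
By part (ii), the divisor on the right is supported in a fixed finite set. By Lemma \ref{lem:order} its multiplicities are bounded, also at the points of $S$. So $u_n$ and $v_n$ have boundedly many common zeros.
\end{proof}

Theorem \ref{thm:squarefree} now follows from Lemma \ref{lem:reduction}.

\end{document}
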